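\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\ch}{\mathcal H}
\newcommand{\ce}{\mathcal E}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}

\title[The symmetry threshold for a fourth order NLS]{On the symmetry threshold for
the ground states of a fourth order NLS and the sharp extension inequality on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ground states of $\Delta^2\phi+b\Delta\phi+\omega\phi=|\phi|^{p-1}\phi$
in $\R^3$, for $b>0$ and $\omega$ close to the threshold $b^2/4$. We show that there
is a single critical power $p_c(\omega)<3$, and we find its asymptotics. Above $p_c$
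the ground state is unique, radial and non-degenerate. Below $p_c$ no ground state is
radial. At $p_c$ radial and non-radial ground states coexist, so uniqueness fails even
modulo rotations. It fails for the normalized waves as well. For the cubic equation we
compute the critical mass and prove orbital stability of each normalized wave just
above it.

The main ingredient is a new sharp inequality: constants maximize the Fourier extension
inequality $L^2(S^2)\to L^q(\R^3)$ for every real $q\ge4$. Previously this was known
for even integers $q$.
\end{abstract}

\maketitle

\section{Introduction}
We consider the fourth order Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta^2u+b\Delta u-|u|^{p-1}u=0,\qquad (t,x)\in\R\times\R^3,\quad p>1,
\end{equation}
a model for laser beams with higher order dispersion \cite{KS}. We take $b>0$. Then
the two dispersive terms compete, and the symbol $|\xi|^4-b|\xi|^2$ attains its minimum
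$-b^2/4$ on a sphere. After scaling, $b=2$. Standing waves $e^{-i\omega t}\phi$ with
$\omega=1+\ve^2$, $\ve>0$, solve
\begin{equation}\label{prof}
(\Delta+1)^2\phi+\ve^2\phi=|\phi|^{p-1}\phi .
\end{equation}

Throughout, $q=p+1$. A \emph{ground state} is a solution of \eqref{prof} which
minimizes
\begin{equation}\label{quot}
Q_\ve[\phi]/\|\phi\|_q^2,\qquad Q_\ve[\phi]=\|(\Delta+1)\phi\|_2^2+\ve^2\|\phi\|_2^2,
\end{equation}
over $H^2(\R^3)\setminus\{0\}$. A \emph{normalized wave} of mass $\la$ is a solution of
\begin{equation}\label{norm}
E[\phi]=\tfrac12\|(\Delta+1)\phi\|_2^2-\tfrac1q\|\phi\|_q^q\to\min,\qquad \|\phi\|_2^2=\la .
\end{equation}
Here $E$ differs from the usual energy by the constant $\la/2$. We call a wave
\emph{radial} if it is radial about some point. A real wave is \emph{non-degenerate} if
the kernel of $\mathcal L_+=(\Delta+1)^2+\ve^2-p|\phi|^{p-1}$ is spanned by
$\partial_1\phi,\partial_2\phi,\partial_3\phi$.

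\subsection{Previous results}
\subsubsection{The fourth order NLS}
Posukhovskyi and Stefanov \cite{PS} constructed normalized waves for the Kawahara
equation and for fourth order NLS models. They proved spectral stability under a
technical condition, and they named uniqueness and non-degeneracy as the main open
problems. In dimensions $d\ge2$ they treated only $b<0$. Bonheure, Casteras, dos Santos
and Nascimento \cite{BCSN} obtained non-degeneracy in parts of the region $b<0$.
Lenzmann and Sok \cite{LS} proved that ground states are radial when $b\le0$ and $p$ is
an odd integer.

For $b>0$, the existence theory is developed in \cite{FJMM}. The closest work to ours
is that of Lenzmann and Weth \cite{LW}. They showed that for fixed $p<1+\frac4{d-1}$ and
small $\ve$ no ground state is radial; see also \cite{MO}. For $p\ge1+\frac4{d-1}$ they
expressed the leading order of the minimum in \eqref{quot} through the best constant in
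the Stein--Tomas inequality. The symmetry of the ground states was left open in that
range, which for $d=3$ is $p\ge3$. Recent numerical work on competing dispersion is in
\cite{KR}.

\subsubsection{The sharp extension inequality}
Let $\sigma$ be the uniform probability measure on $S^2$, and put
\[
\ce f(x)=\int_{S^2}f(\theta)e^{ix\cdot\theta}d\sigma(\theta),\qquad
j(x)=\ce1(x)=\frac{\sin|x|}{|x|},\qquad I_q=\int_{\R^3}|j|^q\,dx .
\]
By the Stein--Tomas theorem, $\ce:L^2(\sigma)\to L^q(\R^3)$ is bounded exactly when
$q\ge4$. Foschi \cite{F} proved that constants are maximizers for $q=4$, and the complex
maximizers were described by Christ and Shao \cite{CS}. Oliveira e Silva and
Quilodr\'an \cite{OQ} treated all even $q\ge6$; see also \cite{CO}. These proofs write
$\|\ce f\|_q$ as the $L^2$ norm of a convolution, which requires $q$ to be even. We know
of no earlier determination of the maximizers for any other finite $q$.

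\subsection{Main results: the extension inequality}
\begin{theorem}[Sharp extension inequality on $S^2$]\label{T1}
For every real $q\ge4$ and every $f\in L^2(\sigma)$,
\[
\int_{\R^3}|\ce f|^q\,dx\le I_q\,\|f\|_{L^2(\sigma)}^q .
\]
Equality holds if and only if $f(\theta)=ce^{iy\cdot\theta}$ with $c\in\mathbf C$ and
$y\in\R^3$.
\end{theorem}

\noindent{\bf Remark:} The case $q=4$ is Foschi's theorem, which we use. For $q>4$ the
proof centers a maximizer at its highest point and compares it with its spherical mean.
The Euler--Lagrange equation shows that, unless the two coincide, the maximizer is low.
A low function cannot have a large $L^q$ norm.

\subsection{Main results: fourth order NLS waves}
\begin{theorem}[Symmetry, uniqueness and non-degeneracy of the ground states]\label{T2}
Let $1<p_1<3<p_2<\infty$. There is $\ve_0>0$ such that for each $\ve\in(0,\ve_0)$ there
is $p_c(\ve)\in(p_1,3)$ with the following properties.
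\begin{enumerate}
\item If $p_c<p\le p_2$, the ground state of \eqref{prof} is unique up to translation
and phase. It is radial and non-degenerate.
\item If $p_1\le p<p_c$, no ground state is radial.
\item If $p=p_c$, there are both a radial and a non-radial ground state.
\end{enumerate}
Moreover,
\[
p_c(\ve)=3-\frac{2\log(4/3)+o(1)}{\log(1/\ve)}\qquad\text{as }\ve\to0 .
\]
\end{theorem}

\begin{theorem}[The normalized waves]\label{T3}
There are $\la_0>8$ and $p_0<3$ such that the following holds.
\begin{enumerate}
\item Let $p=3$. Normalized waves exist if and only if $\la>8$. For $8<\la\le\la_0$
there are finitely many, up to translation and phase. Each of them is radial,
non-degenerate and orbitally stable in $H^2$ modulo translation and phase.
\item Let $p_0<p<3$. Normalized waves exist for all $\la>0$. For some
$\la\in(0,\la_0)$ there are both a radial and a non-radial normalized wave of mass $\la$.
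\end{enumerate}
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item In $\R^3$, the range $p<3$ in \cite{LW} is therefore exactly the range of powers
for which symmetry breaks as $\ve\to0$.
\item Theorems \ref{T2}(3) and \ref{T3}(2) answer the uniqueness question for
\eqref{nls} negatively, for both notions of ground state. The transition is a jump: as
$\ve\to0$, the ratio of the heights of the non-radial and the radial wave at $p_c$ tends
to zero.
\item For general $b>0$ one has $\ve^2=4\omega/b^2-1$, and the critical mass of the cubic
equation is $4\sqrt{2b}$.
\item We do not classify the non-radial ground states. We also do not treat other
dimensions, or frequencies far from $b^2/4$.
\end{itemize}

Section \ref{s2} collects known results and estimates some Bessel integrals. Theorems
\ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{s3}, \ref{s4} and \ref{s5},
respectively.

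\section{Preliminaries}\label{s2}
\subsection{Herglotz waves}
Let $\ch$ be the real Hilbert space of real-valued functions $u=\ce f$, with
$\|u\|_\ch=\|f\|_{L^2(\sigma)}$. Its elements satisfy $\Delta u=-u$. They lie in
$L^4\cap L^\infty$, together with their derivatives, and so they vanish at infinity. We
have $u(y)=\dpr{u}{j(\cdot-y)}_\ch$. Hence $|u|\le\|u\|_\ch$, and weak convergence in
$\ch$ implies locally uniform convergence.

Let $j_\ell$ be the spherical Bessel functions, so that $j_0=j$. Every $u\in\ch$ has an
expansion
\[
u(x)=\sum_{\ell\ge0}j_\ell(|x|)Y_\ell(x/|x|),\qquad
\|u\|_\ch^2=\sum_{\ell\ge 0}\|Y_\ell\|_{L^2(\sigma)}^2,
\]
where $Y_\ell$ is a real spherical harmonic of degree $\ell$. Let $\ch_2$ be the
subspace $Y_0=Y_1=0$, that is, $u(0)=0$ and $\nabla u(0)=0$. A unit vector $w\in\ch_2$
has zero spherical means, and
\begin{equation}\label{mean}
\text{the spherical mean of }w^2\text{ is }\sum_{\ell\ge2}\beta_\ell j_\ell^2,
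\qquad\beta_\ell\ge0,\quad\sum_{\ell\ge2}\beta_\ell=1 .
\end{equation}
If $\|u\|_\ch=1$, then after a translation and a change of sign $u(0)=\|u\|_\infty$, and
so
\begin{equation}\label{dec}
u=aj+cw,\qquad a=\|u\|_\infty,\quad c=\sqrt{1-a^2},\quad w\in\ch_2,\quad\|w\|_\ch=1 .
\end{equation}

It suffices to consider real functions, both in Theorem \ref{T1} and in \eqref{quot}.
Indeed, $\|u_1+iu_2\|_q^2\le\|u_1\|_q^2+\|u_2\|_q^2$, with equality only if $u_1^2$ and
$u_2^2$ are proportional, while the Hilbert norms add. Thus a complex optimizer which is
real and non-zero at one point is real everywhere.

\subsection{Known results}
We use the following facts.
\begin{enumerate}
\item[(A)] (\cite{F,CS}) For unit vectors $u\in\ch$, $\int u^4\le I_4=\pi^2$, with
equality only for $u=\pm j(\cdot-y)$.
\item[(B)] (Frank, Lieb and Sabin \cite[Section 2]{FLS}, with the sharp Strichartz
constant of \cite{F0}) If $u_n\in\ch$ are unit vectors and $\|u_n\|_\infty\to0$, then
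$\limsup\int u_n^4\le\frac34\pi^2$. This is the value of two antipodal concentrating
Gaussians, which we compute in Lemma \ref{knapp}.
\item[(C)] (Bernstein's inequality in the form of \cite{DS}, applied on lines) For
$u\in\ch$, $u^2+|\nabla u|^2\le\|u\|_\infty^2$.
\item[(D)] (Concentration compactness \cite{L}) Let
$(\ve_n,q_n)\to(\ve,q)\in(0,\infty)\times(2,\infty)$. A sequence with
$Q_{\ve_n}[v_n]=1$ which asymptotically minimizes the corresponding quotients
\eqref{quot} has a subsequence that converges in $H^2$, after translations, to a
minimizer. In particular the minimum is attained and is continuous in $(\ve,q)$.
\end{enumerate}

\subsection{Integrals of Bessel functions}
Write $p_\ell(s)=P_\ell(1-2s^2)$, where $P_\ell$ is the Legendre polynomial, and
$\hat F(\xi)=\int Fe^{-ix\cdot\xi}dx$. Gegenbauer's addition formula gives
$j_\ell(r)^2=\int_0^1j(2sr)p_\ell(s)\,2s\,ds$. Hence, for radial $F$,
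\begin{equation}\label{geg}
\int Fj_\ell^2\,dx=\int_0^1\hat F(2s)p_\ell(s)\,2s\,ds,\qquad
\widehat{j_\ell^2}(\xi)=\frac{\pi^2}{|\xi|}\,p_\ell(|\xi|/2)\mathbf 1_{|\xi|<2}.
\end{equation}
We also use the classical formulas
\begin{equation}\label{mom}
\int_0^1p_\ell\,ds=\frac1{2\ell+1},\qquad
\int_0^1s^2p_\ell\,ds=\frac{-1}{(2\ell-1)(2\ell+1)(2\ell+3)} .
\end{equation}
The function $\widehat{j^4}$ equals $\pi^2(8-3|\xi|)/8$ for $|\xi|\le2$ and
$\pi^2(4-|\xi|)^2/(8|\xi|)$ for $2\le|\xi|\le4$, and it vanishes for $|\xi|\ge4$. It
follows that $I_6=\pi^2/2$, $I_8=\pi^2/3$, and, for $\ell\ge2$,
\begin{equation}\label{bes}
\int j^2j_\ell^2=\frac{\pi^2}{2\ell+1}\le\frac{\pi^2}5,\qquad
\int j^4j_\ell^2=\frac{3\pi^2}{2(2\ell-1)(2\ell+1)(2\ell+3)}\le\frac{\pi^2}{70}.
\end{equation}
Let $\gamma=\frac12+\log2-\gamma_E=0.61593\ldots$, where $\gamma_E$ is Euler's constant.

\begin{lemma}\label{Iq}
The following bounds hold.
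\begin{enumerate}
\item[(a)] $I_{4+\eta}\ge\pi^2e^{-\gamma\eta}$ for $\eta\ge0$.
\item[(b)] $I_{4+\eta}\ge\pi^2\exp\big(-(t+0.091)\eta-1.29(0.533-t)^2\big)$ for
$0<\eta\le2$ and $0.42\le t\le0.533$.
\item[(c)] $I_{q-2}\le\exp\big(\frac{13}{3(q-2)}\big)I_q$ for $q\ge6$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\mathbb E$ be the mean with respect to $\pi^{-2}j^4dx$. In the radial variable
this measure is $\frac4\pi r^{-2}\sin^4r\,dr$. Since
$\sum_{k\in\mathbf Z}(r+k\pi)^{-2}=\sin^{-2}r$,
\[
\mathbb E\log|\sin r|=\frac4\pi\int_0^{\pi/2}\sin^2r\,\log\sin r\,dr=\frac12-\log2 .
\]
For $-2<s<0$,
\[
\int_0^\infty r^{s-1}\sin^4r\,dr=\frac{\pi(4^{-s}-4\cdot2^{-s})}{16\,\Gamma(1-s)\sin(\pi s/2)} .
\]
The logarithmic derivative at $s=-1$ gives $\mathbb E\log r=1-\gamma_E$. Thus
$\mathbb E\log|j|=-\gamma$, and (a) is Jensen's inequality.

(b) For $s\ge0$ put
\[
F(s)=\mathbb E|j|^{2s}-0.725\,(0.678)^s-0.275\,(0.03)^s .
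\]
The operator $(\partial_s-\log0.678)^2(\partial_s-\log0.03)^2$ maps $F$ to a positive
function. By Rolle's theorem, $F$ has at most four zeros, counted with multiplicity. Now
\begin{gather*}
F(0)=0,\qquad F'(0)>1.246-2\gamma>0,\\
F(1)=\tfrac12-0.4998>0,\qquad F(2)<\tfrac13-0.3335<0,
\end{gather*}
and $F(s)>0$ for large $s$. So $F$ vanishes at $0$, in $(1,2)$ and in $(2,\infty)$. A
zero in $(0,1)$ would be multiple, or would be accompanied by a second one, giving five
in all. Hence $F>0$ on $(0,1]$. Taking $s=\eta/2$,
\[
I_{4+\eta}/\pi^2\ge0.725\,e^{-0.195\eta}+0.275\,e^{-1.755\eta}.
\]
Let $v=(t-0.104)/1.56\in[0.2,0.275]$, so that $0.195(1-v)+1.755v=t+0.091$. By the
arithmetic-geometric mean inequality with weights $1-v$ and $v$, the right-hand side is
at least $e^{-(t+0.091)\eta-k}$, where
\begin{align*}
k&=v\log\frac v{0.275}+(1-v)\log\frac{1-v}{0.725}=\int_v^{0.275}\frac{s-v}{s(1-s)}\,ds\\
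&\le\frac{(0.275-v)^2}{0.32}\le1.29(0.533-t)^2 .
\end{align*}

(c) Split $I_s=J_s+T_s$ into the integrals over $|x|<\pi$ and $|x|>\pi$. The product
formula for the sine gives $j(\tau r)\ge j(r)^{\tau^2}$ for $0<\tau<1$ and $r<\pi$.
Changing variables, we see that
\begin{equation}\label{J}
s^{3/2}J_s\text{ is non-decreasing in }s .
\end{equation}
Also $T_4\le4\pi\sum_{k\ge1}\frac{3\pi}8(k\pi)^{-2}=\pi^2/4$, so $T_4\le J_4/3$. Since
$|j|\le1/\pi$ for $|x|>\pi$,
\begin{equation}\label{T}
\frac{T_s}{J_s}\le\frac13\Big(\frac s4\Big)^{3/2}\pi^{4-s}\le\frac4{3s},\qquad s\ge4 .
\end{equation}
Therefore $I_{q-2}\le\big(1+\frac4{3(q-2)}\big)\big(1+\frac2{q-2}\big)^{3/2}J_q$, which
implies (c).
\end{proof}

The second variation at $j$ is governed by
\[
\mu(q)=\sup_{\ell\ge2}\frac{q-1}{I_q}\int|j|^{q-2}j_\ell^2\,dx .
\]
By \eqref{mean},
\begin{equation}\label{sec}
(q-1)\int|j|^{q-2}w^2\le\mu(q)I_q\|w\|_\ch^2,\qquad w\in\ch_2 .
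\end{equation}

\begin{lemma}\label{mu}
We have $\mu(4+\eta)\le\frac35e^{-0.37\eta}$ for $0\le\eta\le2$, and
$\mu(q)\le\frac{11}{63}$ for $q\ge6$.
\end{lemma}
\begin{proof}
H\"older's inequality, \eqref{bes} and Lemma \ref{Iq}(a) give
\[
\mu(4+\eta)\le\tfrac35(1+\eta/3)14^{-\eta/2}e^{\gamma\eta}.
\]
The first claim follows, since $\frac12\log14-\frac13-\gamma>0.37$.

Let $q\ge6$ and $\ell\ge2$. We claim that the two quantities
\[
\frac{q-1}{J_q}\int_{|x|<\pi}j^{q-2}j_\ell^2,\qquad
\frac{q-1}{J_q}\int_{|x|>\pi}|j|^{q-2}j_\ell^2
\]
are at most their values at $q=6$.

Integration by parts gives $J_q=(q-1)\int_{|x|<\pi}j^{q-2}j_1^2$. So the first quantity
is the mean of $(j_\ell/j_1)^2$ with respect to the weight $j^{q-2}j_1^2$. On $(0,\pi)$
the function $j$ decreases, while $j_\ell/j_1$ increases, because
\[
\big(r^2(j_\ell'j_1-j_\ell j_1')\big)'=(\ell(\ell+1)-2)j_\ell j_1>0 .
\]
Hence this mean decreases with $q$. By \eqref{J}, the second quantity is at most its
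value at $q=6$ multiplied by $\frac{q-1}5(q/6)^{3/2}\pi^{6-q}\le1$. This proves the
claim. By \eqref{bes} and \eqref{T},
\[
\mu(q)\le\frac{\pi^2}{14J_6}=\frac{I_6}{7J_6}\le\frac17\cdot\frac{11}9 .\qedhere
\]
\end{proof}

\section{Proof of the sharp extension inequality}\label{s3}
Fix $q>4$, and let $\La\ge I_q$ be the supremum of $\int|u|^q$ over the unit vectors of
$\ch$. It is attained \cite{FVV}. Indeed, $\int|u|^q\le\pi^2\|u\|_\infty^{q-4}$, so after
translations a maximizing sequence has a non-zero weak limit. By the Brezis--Lieb lemma
this limit has norm one and is a maximizer. With $N(s)=|s|^{q-2}s$, a maximizer
satisfies
\begin{equation}\label{EL}
\int N(u)h=\La\dpr uh_\ch,\qquad h\in\ch .
\end{equation}

\subsection{A gap for the height of a maximizer}
\begin{proposition}\label{gap}
Let $u$ be a maximizer with $a=\|u\|_\infty<1$. Put $t=\log(1/a)$ and $y=(q-2)t/2$. Then
\[
y+\tfrac12y^2\ge\log(1/\mu(q)).
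\]
\end{proposition}
\begin{proof}
Write $u$ as in \eqref{dec}, and put $m=aj$ and $u_s=m+scw$. Let
\[
X=\int(|u|^q-|m|^q)=\La-a^qI_q,\qquad Y=\int m\,(N(u)-N(m))=a^2\La-a^qI_q .
\]
The last equality is \eqref{EL} with $h=m$. We apply Taylor's formula to both
integrands. The terms linear in $w$ integrate to zero, because $m$ is radial. With
$d\nu=q(q-1)(1-s)c^2w^2\,ds\,dx$ on $[0,1]\times\R^3$, we obtain
\[
X=\int|u_s|^{q-2}d\nu,\qquad Y=\frac{q-2}q\int m|u_s|^{q-4}u_s\,d\nu .
\]
By H\"older's inequality and \eqref{sec},
\[
\Big(\frac{qY}{(q-2)X}\Big)^{q-2}X\le\int|m|^{q-2}d\nu\le\frac q2a^{q-2}c^2\mu(q)I_q .
\]
Since $\La\ge I_q$, we have $X\ge(1-a^q)I_q$ and
\[
\frac YX=a^2-\frac{a^qc^2I_q}X\ge\frac{a^2-a^q}{1-a^q}.
\]
Consequently
\[
\mu(q)\ge G:=\frac{2(1-a^q)}{q(1-a^2)}\left(\frac{qa(1-a^{q-2})}{(q-2)(1-a^q)}\right)^{q-2}.
\]

Put $n=q/2>2$ and $h(x)=\log(\sinh x/x)$. Then
\[
\log G=-y+h(nt)-h(t)-2(n-1)\big[h(nt)-h((n-1)t)\big].
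\]
From $h(x)=\sum_{i\ge1}\log(1+x^2/(\pi i)^2)$ we get $h''\le\frac13$. So
$k(x)=x^2/6-h(x)$ is convex and increasing on $[0,\infty)$. Substituting $h=x^2/6-k$,
\[
\log G=-y-\tfrac12y^2+2(n-1)\big[k(nt)-k((n-1)t)\big]-\big[k(nt)-k(t)\big].
\]
By convexity, $0\le k(nt)-k(t)\le(n-1)[k(nt)-k((n-1)t)]$. Hence
$\log G\ge-y-\frac12y^2$.
\end{proof}

\subsection{A quantitative form of Foschi's inequality}
The weight $4-|\xi|^2$ below is a variant of the weight $|\xi|^2$ used in \cite{F}.

\begin{proposition}\label{stab}
Let $u\in\ch$ be a unit vector, $a=\|u\|_\infty$ and $c=\sqrt{1-a^2}$. Then
\[
\int u^4\le\pi^2\Big[1-\tfrac45c^2\big(a-\tfrac35c\big)_+^2\Big].
\]
\end{proposition}
\begin{proof}
Use \eqref{dec}, and put $A_k=\pi^{-2}\int j^{4-k}w^k$. Then $A_0=1$ and $A_1=0$. With
$\beta=\beta_2$ from \eqref{mean}, formula \eqref{bes} gives
\begin{equation}\label{A2}
A_2\le\tfrac15\beta+\tfrac17(1-\beta),\qquad P:=2-6A_2\ge\tfrac45 .
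\end{equation}
For all real $a',c'$,
\[
(a'^2+c'^2)^2-\pi^{-2}\int(a'j+c'w)^4=c'^2\big[Pa'^2-4A_3a'c'+(1-A_4)c'^2\big].
\]
This is non-negative by (A). Hence
\begin{equation}\label{disc}
4A_3^2\le P(1-A_4),\qquad 1-\pi^{-2}\int u^4\ge Pc^2\,(a-2A_3c/P)^2 .
\end{equation}
It remains to prove that $|2A_3/P|\le\frac35$.

On $L^2$ functions with Fourier support in $|\xi|\le2$, consider the non-negative,
rotation invariant form
\[
[F,G]=\frac3{8\pi^2}\int(4FG-\nabla F\cdot\nabla G).
\]
Let $g\in\ch$. Integrating $\Delta w^3=6w|\nabla w|^2-3w^3$ against $g$ gives
$\int gw|\nabla w|^2=\frac13\int gw^3$. Therefore
$\int\nabla(gw)\cdot\nabla w^2=-\int gw\,\Delta w^2=\frac43\int gw^3$. Taking $g=j$ and
$g=w$,
\[
[jw,w^2]=A_3,\qquad[w^2,w^2]=A_4 .
\]
Next, $\int|\nabla(jw)|^2=\int w^2(2j^2+\frac12\Delta j^2)$. By \eqref{geg} and
\eqref{mom}, $\int j_\ell^2\,\Delta j^2=-4\pi^2\int_0^1s^2p_\ell\,ds\ge0$ for $\ell\ge2$.
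So
\[
[jw,jw]=\frac3{8\pi^2}\int w^2\big(2j^2-\tfrac12\Delta j^2\big)\le\tfrac34A_2 .
\]

Let $R=\sum\beta_\ell j_\ell^2$ be the spherical mean of $w^2$. By \eqref{geg},
\[
[j_\ell^2,j_m^2]=\frac32\int_0^1(1-s^2)p_\ell p_m\,ds .
\]
This is non-negative. Indeed, $p_\ell p_m$ is a combination of the $p_k$ with
non-negative coefficients, and $\int_0^1(1-s^2)p_k\,ds>0$ by \eqref{mom}. For
$\ell=m=2$, where $p_2=1-6s^2+6s^4$, the value is
$\frac32(\frac{11}{35}-\frac{73}{1155})=\frac{29}{77}>\frac38$. Thus
$[R,R]\ge\frac38\beta^2$.

The function $R$ is orthogonal in this form to $jw$ and to $w^2-R$. The Cauchy--Schwarz
inequality gives
\[
A_3^2=[jw,w^2-R]^2\le\tfrac34A_2\big(A_4-\tfrac38\beta^2\big).
\]
We eliminate $A_4$ between this and \eqref{disc}. With $z=3A_2$,
\[
\Big(\frac{2A_3}P\Big)^2\le\frac{z(1-\frac38\beta^2)}{(2-2z)(2-z)} .
\]
The right-hand side increases with $z$, and $z\le(15+6\beta)/35$ by \eqref{A2}. So it is
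at most $9/25$, provided that
\[
\tfrac9{25}(40-12\beta)(55-6\beta)-35(15+6\beta)\big(1-\tfrac38\beta^2\big)\ge0 .
\]
The left-hand side equals $267(1-\beta)^2+\beta^2(78.75\beta-44.205)$. For
$\beta\ge0.6$ both terms are non-negative. For $\beta\le0.6$ the first exceeds $42$ and
the second exceeds $-16$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{T1}}
Let $u$ be a maximizer. If $a=\|u\|_\infty=1$, then $u=\pm j(\cdot-y)$ by \eqref{dec}.
We assume that $a=e^{-t}<1$ and show that $\La<I_q$, which is a contradiction.

\subsubsection{The case $q=4+\eta$, $0<\eta\le2$}
If $t\le0.42$, then $y\le0.42+0.21\eta$, and Lemma \ref{mu} gives
\[
y+\tfrac12y^2\le0.5082+0.35\eta<\log\tfrac53+0.37\eta\le\log(1/\mu(q)).
\]
So Proposition \ref{gap} forces $t>0.42$.

By (C), $\int u^6=5\int u^4|\nabla u|^2\le5a^2\int u^4-5\int u^6$, that is,
$\int u^6\le\frac56a^2\int u^4$. Since $\frac12\log\frac65>0.091$, H\"older's inequality
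yields
\begin{equation}\label{up}
\La=\int|u|^{4+\eta}\le e^{-(t+0.091)\eta}\int u^4 .
\end{equation}
If $t\ge0.533$, then $t+0.091>\gamma$. So $\La<I_q$ by \eqref{up}, (A) and Lemma
\ref{Iq}(a).

Let $0.42<t<0.533$. Then $c^2>0.568$. The function
$a-\frac35c=e^{-t}-\frac35\sqrt{1-e^{-2t}}$ is convex in $t$. At $t=0.42$ its value
exceeds $0.204$ and its derivative exceeds $-1.01$. Therefore
$a-\frac35c\ge1.8(0.533-t)$, and Proposition \ref{stab} gives
\[
\int u^4\le\pi^2\exp\big(-1.47(0.533-t)^2\big).
\]
Now $\La<I_q$ follows from \eqref{up} and Lemma \ref{Iq}(b).

\subsubsection{The case $q>6$}
We use induction in steps of two, so we may assume the theorem for $q-2$. By Proposition
\ref{gap} and Lemma \ref{mu}, $y+\frac12y^2\ge\log\frac{63}{11}>1.74$. Hence $y>1.1$. By
Lemma \ref{Iq}(c),
\[
\La\le a^2\int|u|^{q-2}\le e^{-4.4/(q-2)}I_{q-2}<I_q .
\]
Theorem \ref{T1} is proved.\qed

\section{The ground states near the threshold}\label{s4}
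\subsection{Variational problem: preliminary steps}
We decompose functions over spheres in frequency, as in \cite{LW}. Let
\[
m_\ve(k)=(k^2-1)^2+\ve^2,\qquad \kappa=\operatorname{Re}\sqrt{1+i\ve}\ge1,\qquad
Z=\frac{4\pi\ve}\kappa .
\]
We equip the real space $H^2$ with the norm $\|u\|_\ve^2=Q_\ve[u]/Z$, and we put
$d\rho=Zk^2dk/(2\pi^2m_\ve(k))$ on $(0,\infty)$. By residues,
\begin{equation}\label{rho}
\int d\rho=1,\qquad\int k^{-2}d\rho=(1+\ve^2)^{-1/2}.
\end{equation}
The density of $\rho$ is at most $\ve/(k-1)^2$, so $\rho(|k-1|>s)\le2\ve/s$.

Set $U_k=Z^{-1}m_\ve(k)\,\ce[\hat u(k\,\cdot)]\in\ch$. Polar coordinates give
\begin{equation}\label{rep}
u(x)=\int U_k(kx)\,d\rho(k),\qquad\|u\|_\ve^2=\int\|U_k\|_\ch^2\,d\rho(k).
\end{equation}
In particular $\iota V(x)=\int V(kx)\,d\rho(k)$ is an isometric embedding of $\ch$. With
$\bar U=\int U_k\,d\rho$ we have
\[
\dpr u{\iota V}_\ve=\dpr{\bar U}V_\ch,\qquad u(0)=\dpr u{\iota j}_\ve,\qquad
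\|u\|_\infty\le\|u\|_\ve .
\]
Since $|U_k(kx)-U_k(x)|\le\min(2,|k-1||x|)\|U_k\|_\ch$, we also have
\begin{equation}\label{loc}
u-\bar U\to0\text{ locally uniformly as }\ve\to0,\text{ uniformly for }\|u\|_\ve\le1 .
\end{equation}

Define
\[
\La(\ve,q)=\max_{\|u\|_\ve=1}\int|u|^q,\qquad\Theta(\ve,q)=\ve^{-(4-q)_+/2}.
\]
A maximizer $u$ satisfies $\La\dpr uh_\ve=\int N(u)h$ for all $h\in H^2$. The real ground
states are exactly the functions $(Z/\La)^{1/(p-1)}u$ with $u$ a maximizer. We call $u$
\emph{centered} if $u(0)=\|u\|_\infty$.

Let $\|u\|_\ve=1$. Minkowski's inequality, (A) and \eqref{rho} give
\begin{equation}\label{L4}
\int u^4\le\pi^2\Big(\int k^{-3/2}d\rho\Big)^2\le\pi^2(1+\ve^2)^{-3/4}.
\end{equation}
Since $\|u\|_2^2\le4\pi/\ve$, H\"older's inequality gives
\begin{equation}\label{Lq}
\int|u|^q\le(4\pi)^{(4-q)/2}\,\Theta\,\Big(\int u^4\Big)^{(q-2)/2},\qquad2\le q\le4 .
\end{equation}

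We call a sequence $(\ve_n,q_n)$ \emph{admissible} if $\ve_n\to0$,
$q_n\to q\in[4,\infty)$, and $\Theta(\ve_n,q_n)$ has a finite limit $\Theta_\infty$.
Along such a sequence $\|v\|_{q_n}\le C\|v\|_{\ve_n}$, by \eqref{L4} and \eqref{Lq}.
Moreover, for every $V\in\ch$,
\begin{equation}\label{tail}
\lim_{R\to\infty}\limsup_{n\to\infty}\|\iota V\|_{L^{q_n}(|x|>R)}=0 .
\end{equation}
Indeed, if $V$ has a finite expansion in spherical harmonics, then
$|\iota V|\le C/(1+|x|)$, and such $V$ are dense in $\ch$.

\subsection{The two types of maximizers}
We first test with a Knapp example, as in \cite{LW,FLS}.

\begin{lemma}\label{knapp}
As $\ve\to0$, $\La(\ve,q)\ge(\frac34\pi^2-o(1))\,\Theta^{1-o(1)}$ uniformly for
$2<q\le4$.
\end{lemma}
\begin{proof}
Let $\delta=\ve^{1/2}\log(1/\ve)$, and write $\theta=(\theta_1,\theta')$. Let $V=\ce f$,
where $f$ is the positive multiple of $e^{-|\theta'|^2/(2\delta^2)}$ with norm one. Then
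$|V|\le\|f\|_{L^1(\sigma)}\le C\delta$. Expanding at the two poles, we find that
\begin{equation}\label{gau}
\delta^{-1}V(s/\delta^2,y/\delta)=\sqrt2\operatorname{Re}
\Big[\frac{e^{is/\delta^2}}{1+is}\,e^{-\frac{|y|^2}{2(1+is)}}\Big]+o(1),
\end{equation}
locally uniformly in $(s,y)\in\R\times\R^2$.

Put $u=\iota V$. For $|x|\le R/\delta^2$,
\[
|u(x)-V(x)|\le C\delta\int\min(2,R|k-1|/\delta^2)\,d\rho=o(\delta),
\]
because $\ve/\delta^2\to0$. So \eqref{gau} holds for $u$ as well. The mean value of
$\cos^4$ is $3/8$, and therefore
\[
\liminf_{\ve\to0}\int u^4\ge\frac32\iint\frac{e^{-2|y|^2/(1+s^2)}}{(1+s^2)^2}\,dy\,ds
=\frac34\pi^2 .
\]
Finally, $\int|u|^q\ge(C\delta)^{q-4}\int u^4$ and $(C\delta)^{q-4}=\Theta^{1-o(1)}$.
\end{proof}

\begin{lemma}\label{van}
If $\ve_n\to0$, $\|u_n\|_{\ve_n}=1$ and $\|u_n\|_\infty\to0$, then
$\limsup\int u_n^4\le\frac34\pi^2$.
\end{lemma}
\begin{proof}
We may assume that $\int u_n^4$ has a positive limit. Let $W_{n,k}\in\ch$ represent the
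functional $V\mapsto\int u_n^3(x)V(kx)\,dx$. Its norm is at most $Ck^{-3/4}$. By
\eqref{rep},
\[
\int u_n^4\le\Big(\int\|W_{n,k}\|_\ch^2\,d\rho\Big)^{1/2}.
\]
By \eqref{rho} and H\"older's inequality, the region $|k-1|>\ve_n^{1/2}$ contributes
$o(1)$. So there are $k_n\to1$ such that $W_n=W_{n,k_n}$ satisfies
$\|W_n\|_\ch\ge\int u_n^4-o(1)$. Next,
\[
|W_n(y)|=\Big|\int u_n^3(x)j(k_nx-y)\,dx\Big|\le C\|u_n\|_{21/5}^3\|j\|_{7/2}\to0
\]
uniformly in $y$. Hence (B) applies to $W_n/\|W_n\|_\ch$, and
\[
\|W_n\|_\ch^2=\int u_n^3(x)W_n(k_nx)\,dx
\le\|u_n\|_4^3\big((\tfrac34\pi^2)^{1/4}+o(1)\big)\|W_n\|_\ch .
\]
Combining the two bounds on $\|W_n\|_\ch$ proves the lemma.
\end{proof}

\begin{proposition}\label{dich}
Let $(\ve_n,q_n)$ be admissible, and let $u_n$ be centered maximizers. Along a
subsequence, one of the following holds.
\begin{enumerate}
\item[(I)] $\|u_n\|_\infty\to1$, $\|u_n-\iota j\|_{\ve_n}\to0$, $\La(\ve_n,q_n)\to I_q$
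and $\Theta_\infty\le\frac43$.
\item[(II)] $\|u_n\|_\infty\to0$, $q=4$ and $\Theta_\infty\ge\frac43$.
\end{enumerate}
\end{proposition}
\begin{proof}
Pass to a subsequence such that $\La_n=\La(\ve_n,q_n)\to\La_\infty$ and
$\bar U_n\rightharpoonup V$ in $\ch$. Testing with $\iota j$ and using \eqref{loc} and
\eqref{tail}, we get $\La_\infty\ge I_q$. By \eqref{loc}, $u_n\to V$ and
$r_n=u_n-\iota V\to0$ locally uniformly. In particular
$V(0)=\lim\|u_n\|_\infty=\|V\|_\infty$. Also $\|r_n\|_{\ve_n}^2\to1-\|V\|_\ch^2$.

We split the integral at $|x|=R$ and use \eqref{tail}. Then
\[
\La_n=\int|V|^q+\int|r_n|^{q_n}+o(1).
\]
Theorem \ref{T1} now gives
\[
\La_\infty\le I_q\|V\|_\ch^q+\La_\infty(1-\|V\|_\ch^2)^{q/2}.
\]

Suppose that $V\ne0$. Then $\|V\|_\ch=1$ and $\int|V|^q=\La_\infty=I_q$. By the equality
case of Theorem \ref{T1}, $V=j$. Hence $\|u_n-\iota j\|_{\ve_n}^2=2-2u_n(0)\to0$. If
$\Theta_\infty>1$, then $q=4$, and Lemma \ref{knapp} gives
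$\pi^2\ge\frac34\pi^2\Theta_\infty$. This is (I).

Suppose that $V=0$. Then $\|u_n\|_\infty\to0$. If $q>4$, \eqref{L4} would give
$\La_\infty=0$, so $q=4$. Lemma \ref{van}, together with \eqref{Lq} when $q_n<4$, gives
$\pi^2\le\La_\infty\le\frac34\pi^2\Theta_\infty$. This is (II).
\end{proof}

\subsection{Uniqueness and non-degeneracy}
\begin{proposition}\label{uniq}
Let $(\ve_n,q_n)$ be admissible, and let $u_n,\tilde u_n$ be centered maximizers which
satisfy (I). For large $n$, $u_n=\tilde u_n$, and the corresponding ground state is
radial and non-degenerate.
\end{proposition}
\begin{proof}
The functions $u_n$ are uniformly bounded, and so is
$((\Delta+1)^2+\ve_n^2)u_n=Z\La_n^{-1}N(u_n)$. By interior elliptic estimates, $u_n\to j$
in $C^2_{loc}$. In particular $D^2u_n(0)$ is invertible for large $n$.

Suppose that $u_n\ne\tilde u_n$ along a subsequence. Then
$h_n=(u_n-\tilde u_n)/\|u_n-\tilde u_n\|_{\ve_n}$ satisfies
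\begin{equation}\label{hn}
\La_n\dpr{h_n}g_{\ve_n}=\int\mathcal V_nh_ng\quad(g\in H^2),\qquad
\dpr{h_n}{u_n+\tilde u_n}_{\ve_n}=0,\qquad\nabla h_n(0)=0,
\end{equation}
where $\mathcal V_n=(q_n-1)\int_0^1|su_n+(1-s)\tilde u_n|^{q_n-2}ds$.

Suppose instead that the ground state is degenerate along a subsequence. We subtract
multiples of the $\partial_iu_n$ from an additional element of the kernel. This gives a
unit vector $h_n$ in the kernel with $\nabla h_n(0)=0$. It satisfies \eqref{hn} with
$\tilde u_n=u_n$; the orthogonality follows by taking $g=u_n$ and using the equation for
$u_n$.

In both cases, \eqref{loc} and elliptic estimates give a subsequence with $h_n\to h$ in
$C^1_{loc}$, where $h\in\ch$ and $\|h\|_\ch\le1$. We have $\nabla h(0)=0$. Also
$h(0)=\lim\dpr{h_n}{\iota j}_{\ve_n}=0$, by (I) and \eqref{hn}. So $h\in\ch_2$.

Take $g=h_n$ in \eqref{hn}. By (I), \eqref{tail} and H\"older's inequality, the integral
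over $|x|>R$ is small, uniformly for large $n$, when $R$ is large. Hence
\[
I_q=\lim\int\mathcal V_nh_n^2=(q-1)\int|j|^{q-2}h^2\le\mu(q)I_q .
\]
This contradicts Lemma \ref{mu}. Finally, if $O$ is a rotation, then $u_n\circ O$ is a
centered maximizer of the same height. By the uniqueness just proved, $u_n$ is radial
for large $n$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{T2}}
Let $q_i=p_i+1$. Let $\La_r(\ve,q)$ be the supremum of $\int|u|^q$ over unit vectors
which are radial about the origin. For such $u$, each $U_k$ is a multiple of $j$. So
\eqref{rep} and \eqref{rho} give
\begin{equation}\label{rad}
|u(x)|\le\min(1,1/|x|).
\end{equation}
Hence $\La_r$ is bounded and Lipschitz in $q\in[\frac72,4]$, with constants independent
of $\ve$. For $q\le\frac72$, interpolation with $\|u\|_2^2\le4\pi/\ve$ gives
$\La_r\le C\ve^{-(7-2q)/3}$. Since $(7-2q)/3<(4-q)/2$ for $q>2$, there is $\alpha<1$ with
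$\La_r\le C\Theta^\alpha$ on $[q_1,4]$. By Lemma \ref{knapp}, there is $K>2$ such that,
for small $\ve$,
\begin{equation}\label{far}
\La>\La_r\qquad\text{whenever }q\ge q_1\text{ and }\Theta(\ve,q)\ge K .
\end{equation}

It remains to study the interval $\mathcal I_\ve=\{q\le q_2:\Theta(\ve,q)\le K\}$. Its
left endpoint tends to $4$ as $\ve\to0$. For $q\in\mathcal I_\ve$, call a maximizer
\emph{high} if $\|u\|_\infty\ge\frac12$, and \emph{low} otherwise. Arguing by
contradiction with Propositions \ref{dich} and \ref{uniq}, we obtain the following,
uniformly on $\mathcal I_\ve$ as $\ve\to0$.
\begin{itemize}
\item A high maximizer has $\|u\|_\infty=1-o(1)$, and it exists only if
$\Theta\le\frac43+o(1)$. It is unique up to translation and sign, radial and
non-degenerate.
\item A low maximizer has $\|u\|_\infty=o(1)$, and it exists only if
$\Theta\ge\frac43-o(1)$. It is not radial. Otherwise \eqref{rad} and dominated
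convergence would give $\La=o(1)$.
\end{itemize}

Fix a small $\ve$. By (D) and the gap between the two heights, the set of
$q\in\mathcal I_\ve$ with a low maximizer is closed. The same holds for high maximizers.
The first set contains the left endpoint of $\mathcal I_\ve$ and contains no $q\ge4$.
Let $q_c$ be its maximum, and put $p_c=q_c-1$.

For $q\in(q_c,q_2]$ all maximizers are high, which proves (1). By closedness both types
occur at $q_c$, which proves (3). It also shows that $\Theta(\ve,q_c)\to\frac43$, and
this is the stated asymptotic formula.

Finally, let $q\in\mathcal I_\ve$ with $q<q_c$. Let $u$ be a low maximizer at $q_c$, of
height $a=o(1)$. Then
\[
\La(\ve,q)\ge\int|u|^q\ge a^{q-q_c}\La(\ve,q_c)
\ge\La_r(\ve,q_c)+(q_c-q)\La(\ve,q_c)\log(1/a).
\]
Here $\La(\ve,q_c)\to\pi^2$. So for small $\ve$ the coefficient
$\La(\ve,q_c)\log(1/a)$ exceeds the Lipschitz constant of $\La_r$, and
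$\La(\ve,q)>\La_r(\ve,q)$. Together with \eqref{far}, this proves (2).\qed

\section{Stability and non-uniqueness of the normalized waves}\label{s5}
Let $3\le q\le4$, and let $\ve_0$ be given by Theorem \ref{T2} with $p_1=2$ and $p_2=4$.

\subsection{Reduction to the ground states}
We use the duality between action and energy minimizers; compare \cite{DST,FJMM}. Let
$S_\ve=E+\frac12\ve^2\|\cdot\|_2^2$ be the action. Its value on the ground states is
\[
\Sigma(\ve)=\min_{v\ne0}\max_{s>0}S_\ve[sv]
=\Big(\frac12-\frac1q\Big)\big(Z\La^{-2/q}\big)^{q/(q-2)} .
\]
Testing with $\iota j$ shows that $\La$ is bounded below for small $\ve$. Together with
the Gagliardo--Nirenberg inequality, this gives
\begin{equation}\label{Sig}
\Sigma(\ve)\le C\ve^{q/(q-2)}\ \text{ for small }\ve,\qquad
\Sigma(\ve)\ge c\,\ve^{5/2}\ \text{ for }\ve\ge1,
\end{equation}
with constants independent of $q\in[3,4]$. Put
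$g_\la(\ve)=\Sigma(\ve)-\frac12\la\ve^2$. Then $\inf_{\ve>0}g_\la\le0$.

\begin{lemma}\label{dual}
The infimum in \eqref{norm} equals $\inf_{\ve>0}g_\la$. The normalized waves of mass
$\la$ are exactly the ground states at the minimum points $\ve>0$ of $g_\la$. If the
infimum is negative, then it is attained, and minimizing sequences are precompact in
$H^2$ up to translations.
\end{lemma}
\begin{proof}
Let $\phi$ be a ground state at $\ve$, and choose $s>0$ with $\|s\phi\|_2^2=\la$. Then
\[
E[s\phi]=S_\ve[s\phi]-\tfrac12\la\ve^2\le g_\la(\ve),
\]
with equality only if $s=1$.

Conversely, let $\|v\|_2^2=\la$ and $E[v]\le0$. Define $\ve>0$ by
$\la\ve^2=\|v\|_q^q-\|(\Delta+1)v\|_2^2$. Then $S_\ve[v]=\max_{s>0}S_\ve[sv]$. So
$E[v]\ge g_\la(\ve)$, with equality only if $v$ is a ground state. This proves the first
two claims.

Let $v_n$ be a minimizing sequence with $\lim E[v_n]<0$. By \eqref{Sig}, the
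corresponding $\ve_n$ stay in a compact subset of $(0,\infty)$. Moreover
$S_{\ve_n}[v_n]-\Sigma(\ve_n)\to0$, so (D) applies.
\end{proof}

\subsection{The cubic equation}
For $q=4$ we have $\Sigma=4\pi^2\ve^2/(\kappa^2\La)$ and $\kappa^2\le(1+\ve^2)^{1/2}$. By
\eqref{L4} and Proposition \ref{dich},
\begin{equation}\label{cub}
\Sigma(\ve)\ge4\ve^2(1+\ve^2)^{1/4},\qquad\lim_{\ve\to0}\Sigma(\ve)/\ve^2=4 .
\end{equation}
If $\la\le8$, then $g_\la>0=\inf g_\la$, and there is no normalized wave. If $\la>8$,
then $\inf g_\la<0$, and normalized waves exist.

Put $\la_0=8(1+\ve_0^2/8)^{1/4}$, and let $8<\la\le\la_0$. By \eqref{cub}, the minimum
points of $g_\la$ form a compact subset of $(0,\ve_0/2)$. By Theorem \ref{T2}, the
normalized waves are radial and non-degenerate.

By uniqueness and (D), the centered ground state depends continuously on
$\ve\in(0,\ve_0)$. The operator $\mathcal L_+$ is invertible on radial functions. Since
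the nonlinearity is a polynomial, the implicit function theorem shows that the ground
state is real analytic in $\ve$. So $g_\la$ is analytic on $(0,\ve_0)$. It is not
constant, since $g_\la(0+)=0$. Therefore it has finitely many minimum points, and the
normalized waves form finitely many orbits under translation and phase.

The cubic equation is globally well posed in $H^2(\R^3)$. Indeed, $H^2$ is an algebra,
and the conserved mass and energy control the $H^2$ norm. By Lemma \ref{dual} and the
argument of Cazenave and Lions \cite{CL}, the set of normalized waves is stable. Its
orbits are at a positive distance from each other, and solutions are continuous in time.
Hence each orbit is stable. This proves Theorem \ref{T3}(1).

\subsection{Conclusion of the proof of Theorem \ref{T3}}
Let $q<4$. By \eqref{Sig}, $\Sigma(\ve)/\ve^2\to0$ as $\ve\to0$. So normalized waves exist
for all $\la>0$. Now take $q$ close to $4$. By \eqref{Sig}, \eqref{cub} and the
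continuity of $\Sigma$ in $(\ve,q)$, all minimum points of $g_\la$ with $\la\le\la_0$ lie
in $(0,\ve_0/2)$.

For $\la=\la_0$, the minimum of $g_\la$ stays below a negative constant as $q\to4$. So
the minimum points stay away from $0$, and $\Theta\to1$ at these points. Thus, for $q$
close to $4$, all normalized waves of mass $\la_0$ are radial. Fix such a $q$. As
$\la\to0$ the minimum points tend to $0$, because they satisfy
$\Sigma(\ve)/\ve^2<\la/2$. By \eqref{far}, no normalized wave of small mass is radial.

By the proof of Theorem \ref{T2}, a maximizer with $\ve<\ve_0$ is radial if and only if
$\Theta\le K$ and $\|u\|_\infty\ge\frac12$. It is non-radial if and only if $\Theta\ge K$
or $\|u\|_\infty\le\frac12$. Both conditions are closed. By Lemma \ref{dual} and (D), the
set of $\la\in(0,\la_0]$ with a radial normalized wave is relatively closed, and so is
the set with a non-radial one. These two sets are non-empty and cover $(0,\la_0]$, so
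they intersect. This proves Theorem \ref{T3}(2).\qed

\begin{thebibliography}{99}
\bibitem{BCSN} D. Bonheure, J.-B. Casteras, E. Moreira dos Santos, R. Nascimento,
\emph{Orbitally stable standing waves of a mixed dispersion nonlinear Schr\"odinger
equation}, SIAM J. Math. Anal. {\bf 50} (2018), 5027--5071.

\bibitem{CO} E. Carneiro, D. Oliveira e Silva, \emph{Some sharp restriction inequalities
on the sphere}, Int. Math. Res. Not. (2015), 8233--8267.

\bibitem{CL} T. Cazenave, P.-L. Lions, \emph{Orbital stability of standing waves for some
nonlinear Schr\"odinger equations}, Comm. Math. Phys. {\bf 85} (1982), 549--561.

\bibitem{CS} M. Christ, S. Shao, \emph{On the extremizers of an adjoint Fourier
restriction inequality}, Adv. Math. {\bf 230} (2012), 957--977.

\bibitem{DST} S. Dovetta, E. Serra, P. Tilli, \emph{Action versus energy ground states in
nonlinear Schr\"odinger equations}, Math. Ann. {\bf 385} (2023), 1545--1576.

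\bibitem{DS} R. J. Duffin, A. C. Schaeffer, \emph{Some inequalities concerning functions
of exponential type}, Bull. Amer. Math. Soc. {\bf 43} (1937), 554--556.

\bibitem{FVV} L. Fanelli, L. Vega, N. Visciglia, \emph{On the existence of maximizers for
a family of restriction theorems}, Bull. Lond. Math. Soc. {\bf 43} (2011), 811--817.

\bibitem{FJMM} A. J. Fern\'andez, L. Jeanjean, R. Mandel, M. Mari\c s,
\emph{Non-homogeneous Gagliardo--Nirenberg inequalities in $\R^N$ and applications to a
biharmonic non-linear Schr\"odinger equation}, J. Differential Equations {\bf 330}
(2022), 1--65.

\bibitem{F0} D. Foschi, \emph{Maximizers for the Strichartz inequality}, J. Eur. Math.
Soc. {\bf 9} (2007), 739--774.

\bibitem{F} D. Foschi, \emph{Global maximizers for the sphere adjoint Fourier restriction
inequality}, J. Funct. Anal. {\bf 268} (2015), 690--702.

\bibitem{FLS} R. L. Frank, E. H. Lieb, J. Sabin, \emph{Maximizers for the Stein--Tomas
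inequality}, Geom. Funct. Anal. {\bf 26} (2016), 1095--1134.

\bibitem{KS} V. I. Karpman, A. G. Shagalov, \emph{Stability of solitons described by
nonlinear Schr\"odinger-type equations with higher-order dispersion}, Phys. D {\bf 144}
(2000), 194--210.

\bibitem{KR} C. Klein, S. Roudenko, \emph{Ground states to bi-harmonic nonlinear
Schr\"odinger equations with competing dispersion}, arXiv:2609.13783.

\bibitem{LS} E. Lenzmann, J. Sok, \emph{A sharp rearrangement principle in Fourier space
and symmetry results for PDEs with arbitrary order}, arXiv:1805.06294.

\bibitem{LW} E. Lenzmann, T. Weth, \emph{Symmetry breaking for ground states of
biharmonic NLS via Fourier extension estimates}, J. Anal. Math. {\bf 152} (2024),
777--800.

\bibitem{L} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of
variations. The locally compact case, parts 1 and 2}, Ann. Inst. H. Poincar\'e Anal. Non
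Lin\'eaire {\bf 1} (1984), 109--145 and 223--283.

\bibitem{MO} R. Mandel, D. Oliveira e Silva, \emph{Block-radial symmetry breaking for
ground states of biharmonic NLS}, Calc. Var. Partial Differential Equations {\bf 63}
(2024).

\bibitem{OQ} D. Oliveira e Silva, R. Quilodr\'an, \emph{Global maximizers for adjoint
Fourier restriction inequalities on low dimensional spheres}, J. Funct. Anal. {\bf 280}
(2021), 108825.

\bibitem{PS} I. Posukhovskyi, A. Stefanov, \emph{On the normalized ground states for the
Kawahara equation and a fourth order NLS}, Discrete Contin. Dyn. Syst. {\bf 40} (2020),
4131--4162.
\end{thebibliography}
\end{document}
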